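\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\step}[1]{\smallskip\noindent{\em #1}}
\newcommand{\pl}{\mathord{+}}
\newcommand{\mi}{\mathord{-}}

\begin{document}

\title{\bf Localized Modes of the Schr\"odinger Operator with the Rudin--Shapiro Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the discrete Schr\"odinger operator whose potential is $\lambda$ times a
sequence from the Rudin--Shapiro hull. Its spectrum is a Cantor set of measure zero,
and the absence of eigenvalues has been expected but not proved. We show that this
expectation fails for every $|\lambda|\geq 1$. For an explicit two-sided extension of
the Rudin--Shapiro sequence the operator has infinitely many eigenvalues, one of which
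is an end point of the spectrum. The eigenfunctions decay at least like
$e^{-c\sqrt{|k|}}$. The potential is viewed as an interface of two self-similar
half-lines, and eigenvalues are found by matching the ratio functions of the decaying
solutions. The interface reappears inside each half-line on all scales. An ordering of
the ratio functions at the spectral edge shows that these copies are detuned enough
for the decay to survive. We also find that the integrated density of states is not
H\"older continuous.
\end{abstract}

\section{Introduction}\label{S:intro}

Schr\"odinger operators on $\ell^2(\Z)$ with an aperiodic potential generated by a
primitive substitution are standard models of one-dimensional quasicrystals. They have
no absolutely continuous spectrum, by Kotani \cite{Kot} and Last \& Simon \cite{LS},
and their spectrum is a Cantor set of measure zero, see Lenz \cite{Lenz} and Liu et
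al.\ \cite{LTWW}. It remains to decide between point spectrum and singular continuous
spectrum. Eigenvalues are usually excluded in one of two ways. One uses local
repetitions, as in Damanik et al.\ \cite{DKL} for Sturmian potentials and in Damanik
\cite{DamPD} for period doubling. The other uses local reflection symmetries, as in
Hof et al.\ \cite{HKS}.

Among the classical examples the Rudin--Shapiro potential is the least understood. It
contains only finitely many palindromes, see Allouche \cite{All} and Baake
\cite{Baa}, and repetition arguments have not settled the matter either. Its
eigenvalue problem is raised in Damanik \cite[Section 9]{Dam00}, and the survey
\cite{Dam07} records almost sure and uniform absence of eigenvalues as open but
expected. We show that uniform absence of eigenvalues is false. In particular, a
classical example gives a negative answer to the question in \cite[Section 8]{Dam17}
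whether the spectrum is purely singular continuous throughout the class of primitive
substitution Hamiltonians.

The Rudin--Shapiro sequence has the same two-point correlations as a random sequence,
and for this reason it has been much studied in physics. Dulea et al.\
\cite{DJR1,DJR2} reported numerical and trace map evidence for localized states,
including weakly localized states of zero energy at particular couplings. Kroon \&
Riklund \cite{KR} argued for singular continuous spectrum. We know of no earlier proof
that an operator of this family has an eigenvalue. The closest rigorous results known
to us concern other potentials. Liu et al.\ \cite{LQY} found pseudo-localized
solutions for the Thue--Morse potential, and Eichinger \& Gohlke \cite{EG} found an
eigenvalue for a substitution that is not primitive.

Our method is that of Dohnal, Plum \& Reichel \cite{DPR} for the interface of two
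periodic media, a problem treated earlier by Korotyaev \cite{Kor}. In \cite{DPR} an
eigenvalue is obtained by gluing the two decaying half-line solutions. The gluing
condition is an equality of two ratio functions that are monotone in the energy. It is
solved by the intermediate value theorem, once a variational argument has provided an
ordering at the spectral edge. In our setting there are no gaps to work in and no
Bloch functions, so the decay has to be proved together with the matching. We glue
finite blocks of length $2^n$ and let $n\to\infty$. The bookkeeping is in the spirit
of the avalanche principle of Goldstein \& Schlag \cite{GS}, except that one junction
on every scale is nearly resonant.

To be precise, let $w\mapsto\bar w$ change all signs in a word over $\{\pl,\mi\}$, and
define the {\em blocks of level $n$}, namely $A_n,B_n,\bar A_n,\bar B_n$, by
\begin{equation}\label{E:AB}
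A_0=B_0=\pl,\qquad A_{n+1}=A_nB_n,\qquad B_{n+1}=A_n\bar B_n .
\end{equation}
The words $A_n$ converge to the Rudin--Shapiro sequence. A finite word is {\em legal}
if it occurs in some $A_n$. The {\em hull} $\Omega\subset\{\pm1\}^{\Z}$ consists of the
sequences all of whose finite subwords are legal. For $\omega\in\Omega$ we consider
\begin{equation}\label{E:H}
H_\omega\psi=E\psi,\qquad
(H_\omega\psi)(k)=\psi(k+1)+\psi(k-1)+\lambda\omega_k\psi(k),\quad k\in\Z .
\end{equation}
Every $\omega\in\Omega$ contains every legal word, and the spectrum $\Sigma$ of
$H_\omega$ does not depend on $\omega$. To describe the blocks from their right ends, put
\[
(X_n,Y_n)=(\bar A_n,B_n)\ \text{ for even } n,\qquad
(X_n,Y_n)=(A_n,\bar B_n)\ \text{ for odd } n .
\]
Then \eqref{E:AB} becomes
\begin{equation}\label{E:XY}
Y_{n+1}=X_nY_n,\qquad X_{n+1}=\bar X_nY_n .
\end{equation}
Since
\begin{equation}\label{E:A3}
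A_{n+3}=A_nB_nA_n\bar B_nA_nB_n\bar A_nB_n ,
\end{equation}
all blocks and all words $Y_nA_n$ are legal. The words $Y_n|A_n$, with $A_n$ starting
at the site $0$, therefore converge to an element
\[
\omega^*=\cdots\mi\mi\mi\pl\pl\pl\mi\pl\,|\,\pl\pl\pl\mi\pl\pl\mi\pl\cdots
\]
of $\Omega$. It is our interface, and its right half is the Rudin--Shapiro sequence
itself. We prove that {\em for every $|\lambda|\geq1$ the operator $H_{\omega^*}$ has
infinitely many eigenvalues}, with eigenfunctions satisfying
\begin{equation}\label{E:decay}
|\psi(k)|\leq Ce^{-c\sqrt{|k|}}
\end{equation}
for some $C,c>0$ depending on $\psi$. We do not settle the range $0<|\lambda|<1$, and
we do not determine the spectral type for almost every $\omega$.

Section \ref{S:blocks} collects the facts on finite blocks and proves the ordering of
their ratio functions at the top of the spectrum. Section \ref{S:match} follows the
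matching condition from one level to the next. Section \ref{S:edge} shows that
$\max\Sigma$ is an eigenvalue, and Section \ref{S:inside} constructs the other
eigenvalues. Until Corollary \ref{C:all} we assume $\lambda\geq1$.

\section{Ratio Functions of the Finite Blocks}\label{S:blocks}

For a word $w$ of length $N$ let $H_w$ be the $N\times N$ matrix with diagonal entries
$\lambda w_j$ and ones next to the diagonal. For real $E\notin\sigma(H_w)$ let
$G_w=(E-H_w)^{-1}$ and
\[
\ell(w)=G_w(1,1),\qquad r(w)=G_w(N,N),\qquad \tau(w)=G_w(1,N)=\frac1{\det(E-H_w)} .
\]
The first two are {\em ratio functions}: $\ell(w)=\psi(1)/\psi(0)$ for the solution
with $\psi(N+1)=0$, and $r(w)=\psi(N)/\psi(N+1)$ for the solution with $\psi(0)=0$.
The mismatch at a junction $v|w$ is
\[
J(v,w)=1-r(v)\ell(w).
\]
The next two lemmas are standard.

\begin{lemma}\label{L:glue}
The functions $\ell(w)$ and $r(w)$ decrease strictly in $E$ on every interval disjoint
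from $\sigma(H_w)$. If $E\notin\sigma(H_v)\cup\sigma(H_w)$ and $J=J(v,w)$, then
$E\in\sigma(H_{vw})$ if and only if $J=0$. If $J\neq0$, then
\begin{equation}\label{E:glue}
\tau(vw)=\frac{\tau(v)\tau(w)}J,\quad
\ell(vw)=\ell(v)+\frac{\tau(v)^2\ell(w)}J,\quad
r(vw)=r(w)+\frac{\tau(w)^2r(v)}J ,
\end{equation}
and the first column of $G_{vw}$ equals
\begin{equation}\label{E:column}
G_v(\cdot,1)+\frac{\tau(v)}J\,\ell(w)\,G_v(\cdot,|v|)\ \text{ on } v,\qquad
\frac{\tau(v)}J\,G_w(\cdot,1)\ \text{ on } w .
\end{equation}
The last column is given by the mirror image of \eqref{E:column}.
\end{lemma}

\begin{proof}
Monotonicity follows from $\partial_EG_w=-G_w^2$. Expansion of the determinant gives
$\det(E-H_{vw})=J/(\tau(v)\tau(w))$. Let $g$ be the first column of $G_{vw}$ and
$N=|v|$. Then $g=G_v(\cdot,1)+g(N+1)G_v(\cdot,N)$ on $v$ and $g=g(N)G_w(\cdot,1)$ on
$w$. Evaluation at $N$ and $N+1$ gives $g(N)=\tau(v)/J$ and $g(N+1)=\ell(w)g(N)$. This
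proves \eqref{E:column}, and \eqref{E:glue} follows from it and its mirror image.
\end{proof}

We call $w$ {\em subcritical} at $E$ if $E>\max\sigma(H_w)$, and we put
\[
E_*=\max\Sigma,\qquad E_n=\max\sigma(H_{Y_nA_n}).
\]

\begin{lemma}\label{L:pos}
\begin{itemize}
\item[(a)] If $w$ is subcritical, then $G_w$ has positive entries and
$\tau(w)^2\leq\ell(w)r(w)$.
\item[(b)] If $v$ is a proper subword of $w$, then $\max\sigma(H_v)<\max\sigma(H_w)$.
\item[(c)] If $vw$ is subcritical, then $0<J(v,w)<1$. If $vw'$ is subcritical as well
and $\ell(w)\leq\ell(w')$, then $\ell(vw)\leq\ell(vw')$. The mirror statement holds for $r$.
\item[(d)] $E_n$ increases strictly to $E_*$, and every legal word is subcritical at $E_*$.
\end{itemize}
\end{lemma}

\begin{proof}
The matrix $H_w+\lambda$ is nonnegative and irreducible. Hence (a) and (b) follow from
the Neumann series, the positive definiteness of $G_w$ and the Perron--Frobenius
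theorem. Part (c) follows from (a), (b) and \eqref{E:glue}. By the variational
principle $E_*$ is the supremum of $\max\sigma(H_w)$ over all legal $w$. Together with
(b) this gives (d).
\end{proof}

The signs at the ends of a block play a central role. For $n\geq1$ the blocks
$A_n,B_n$ begin with $\pl$, and the blocks $X_n,Y_n$ end with $\pl$. Let $O_n$ be the
block with $\pl$ at both ends.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
(first, last letter) & $A_n$ & $B_n$ & $\bar A_n$ & $\bar B_n$ & $O_n$\\ \hline
$n$ even & $(\pl,\mi)$ & $(\pl,\pl)$ & $(\mi,\pl)$ & $(\mi,\mi)$ & $B_n$\\ \hline
$n$ odd & $(\pl,\pl)$ & $(\pl,\mi)$ & $(\mi,\mi)$ & $(\mi,\pl)$ & $A_n$\\ \hline
\end{tabular}
\end{center}
By \eqref{E:AB},
\begin{equation}\label{E:O}
\begin{array}{lll}
O_{n+2}=(A_nB_n)(\bar A_nB_n),&\ \bar O_{n+2}=(\bar A_n\bar B_n)(A_n\bar B_n)&\text{ for even }n,\\[2pt]
O_{n+2}=(A_nB_n)(A_n\bar B_n),&\ \bar O_{n+2}=(\bar A_n\bar B_n)(\bar A_nB_n)&\text{ for odd }n.
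\end{array}
\end{equation}
In both cases the three junctions displayed in $\bar O_{n+2}$ have the types
$\pl|\mi$, $\mi|\mi$ and $\mi|\pl$, and the last of these occurs at an odd level. We write
\[
T_n=\max\{|\tau(w)|: w\text{ a block of level }n\},\qquad
\varrho_n=|\tau(\bar O_n)/\tau(O_n)| .
\]
The following lemma says that at $E_*$ the ratio functions are ordered by the end
letter alone, on all levels.

\begin{lemma}\label{L:order}
Let $E=E_*$ and $\beta=1/(2\lambda+2)$. For all $n\geq3$,
\begin{equation}\label{E:order}
\begin{array}{ll}
\frac23\leq\ell(A_n),\ell(B_n)\leq2,&\qquad\beta\leq\ell(\bar A_n),\ell(\bar B_n)\leq\frac13,\\[4pt]
\frac12\leq r(X_n),r(Y_n)\leq\frac32,&\qquad\beta\leq r(\bar X_n),r(\bar Y_n)\leq\frac38 .
\end{array}
\end{equation}
Moreover, $T_n\to0$ and $\varrho_n\to0$.
\end{lemma}

\begin{proof}
Put $x=E_*-\lambda$, $y=E_*+\lambda$ and $t_n=\tau(\bar O_n)$. The word
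$\pl\pl\pl\pl$ is legal, so $\varphi<x\leq2$ with $\varphi=(1+\sqrt5)/2>1.6$. Also
$x+2\leq y\leq1/\beta$. For legal words we have
\begin{equation}\label{E:cf}
\ell(\pl v)=\frac1{x-\ell(v)},\qquad \ell(\mi v)=\frac1{y-\ell(v)},\qquad\ell(\emptyset)=0,
\end{equation}
and similarly for $r$. The number $\tau(w)$ is the product of the values of $\ell$ over
all nonempty suffixes of $w$, and also of the values of $r$ over all nonempty prefixes.

\step{Step 1: the lower bounds and the ends with $\pl$.}
For $n\geq2$ the blocks $A_n,B_n$ begin with $\pl\pl$, and $X_n,Y_n$ end with $\pl$.
Thus \eqref{E:cf} gives all four lower bounds. The words $Y_nA_n$ and $X_nB_n$ are
legal, so $J>0$ at these junctions. This gives the upper bounds $2$ and $\frac32$.

\step{Step 2: the ends with $\mi$ on the lowest levels.}
We use \eqref{E:cf} with $x>1.6$ and $y>3.6$. Along the prefixes of
$\bar B_2=\mi\mi\pl\mi$ the values of $r$ are below $0.28$, $0.31$, $0.78$, $0.355$.
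Along its suffixes the values of $\ell$ are below $0.28$, $0.76$, $0.36$, $0.31$.
Next, if $\ell(v)<2$, then $\ell(\mi v)<0.625$, $\ell(\mi\mi v)<0.34$ and
$\ell(\mi\mi\mi v)<0.31$. This applies to $\bar A_2$, $\bar A_3$ and $\bar B_3$, for
which $v=\pl$, $v=\pl\bar B_2$ and $v=\pl\pl\pl\mi\pl$, respectively. Indeed
$\ell(\pl\bar B_2)<0.78$, and the last word is a proper prefix of $A_3$. Finally
$x>\varphi$ gives $r(\pl\pl\pl)<\varphi$, and hence $r(\pl\pl\pl\mi)<\frac12$. Altogether
\[
\ell(\bar A_n),\ell(\bar B_n)<0.31\ \ (n=2,3),\quad r(\bar Y_2)<0.355,\quad
r(\bar X_2)<\tfrac12,\quad t_3<t_2<\tfrac1{40}.
\]
So \eqref{E:order} holds for $n=2$ with the weaker bound $\frac12$ for $r(\bar X_2)$.
This is what we mean by \eqref{E:order} on level $2$.

\step{Step 3: propagation over two levels.}
Assume \eqref{E:order} on level $n\geq2$ and $t_n\leq\frac1{40}$. We claim that
\begin{align}
\ell(\bar A_k),\ell(\bar B_k)&\leq\ell(\bar A_n)+8t_n^2\quad(k=n+1,n+2)&&\text{if $n$ is odd},\label{E:propl}\\
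r(\bar X_k),r(\bar Y_k)&\leq r(\bar Y_n)+3t_n^2\quad(k=n+1,n+2)&&\text{if $n$ is even}.\label{E:propr}
\end{align}
Let $n$ be odd. Each block in \eqref{E:propl} has the form $\bar A_nv$. If
$\ell(v)<1/r(A_n)$, then by \eqref{E:glue}
\[
\ell(\bar A_nv)=\ell(\bar A_n)+\frac{t_n^2}{1/\ell(v)-r(\bar A_n)}
\leq\ell(\bar A_n)+\frac{t_n^2}{r(A_n)-r(\bar A_n)}\leq\ell(\bar A_n)+8t_n^2 .
\]
For $k=n+1$ we have $v\in\{B_n,\bar B_n\}$. Then $A_nv$ is legal, which gives the
required bound on $\ell(v)$. For $k=n+2$ we have $v=\bar B_nU$ with
$U\in\{B_{n+1},\bar B_{n+1}\}$. In both cases $\ell(U)\leq\ell(A_{n+1})$. For
$U=A_n\bar B_n$ this follows from $\ell(\bar B_n)\leq\ell(B_n)$, and for
$U=\bar B_{n+1}$ from the case $k=n+1$. Since $A_n\bar B_nA_{n+1}=Y_{n+1}A_{n+1}$ is
legal, we obtain $\ell(v)\leq\ell(\bar B_nA_{n+1})<1/r(A_n)$.

Let $n$ be even. Each block in \eqref{E:propr} has the form $u\bar B_n$. Since
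$\ell(B_n)-\ell(\bar B_n)\geq\frac13$, it suffices in the same way to show
$r(u)<1/\ell(B_n)$. For $k=n+1$ the word $uB_n$ is legal. For $k=n+2$ we have $u=UA_n$
with $U\in\{X_{n+1},\bar X_{n+1}\}$. Here $r(U)\leq r(Y_{n+1})$, by \eqref{E:XY} and
$r(\bar X_n)\leq r(X_n)$ in the first case, and by the case $k=n+1$ in the second.
Since $Y_{n+1}A_nB_n$ is legal, $r(u)\leq r(Y_{n+1}A_n)<1/\ell(B_n)$.

\step{Step 4: closing the induction.}
Assume \eqref{E:order} on levels $n$ and $n+1$. The three junctions in $\bar O_{n+2}$
have $J\geq\frac12$, $J\geq\frac56$ and $J\geq\frac14$. Besides two copies of
$\bar O_n$, this word contains one block of type $(\pl,\mi)$ and one of type
$(\mi,\pl)$. By Lemma \ref{L:pos}(a) these have $\tau^2\leq1$ and $\tau^2\leq\frac12$.
Hence
\[
t_{n+2}\leq\tfrac1{\sqrt2}\cdot\tfrac{48}5\,t_n^2\leq7t_n^2 .
\]
For $t_n\leq\frac1{40}$ this gives $t_{n+2}\leq t_n/5$, so the sum of the $t_n^2$ over
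either parity stays below $\frac1{1500}$. Because $0.31+\frac8{1500}<\frac13$ and
$0.355+\frac3{1500}<\frac38$, we can apply Step 3 and the last estimate alternately
for $n=2,3,4,\dots$. This proves \eqref{E:order}.

\step{Step 5: the limits.}
By \eqref{E:glue} and \eqref{E:order}, each of the four bounded sequences $\ell(A_n)$,
$\ell(\bar A_n)$, $r(Y_n)$, $r(\bar Y_n)$ grows in each step by at least $\beta\tau^2$,
where $\tau$ belongs to the same block. Hence $T_n\to0$.

Next we compare the junctions in \eqref{E:O}. For even $n\geq2$ we have
$J(U,B_n)\leq J(U,\bar B_n)$ for $U\in\{A_n,\bar A_n\}$. For odd $n\geq1$ we have
$J(A_n,U)\leq J(\bar A_n,U)$ for $U\in\{B_n,\bar B_n\}$. The central junction has
$J\leq1$ in $O_{n+2}$ and $J\geq\frac14$ in $\bar O_{n+2}$. Thus
$\varrho_{n+2}\leq4\varrho_n^2$ for $n\geq1$. Finally,
\[
\varrho_1=\frac{x^2-1}{y^2-1}\leq\frac{x-1}{x+3}\leq\frac15,\qquad
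\varrho_2=\varrho_1\,\frac{xy-1-x^2/(x^2-1)}{xy-1-y^2/(y^2-1)}\leq\varrho_1 ,
\]
and therefore $\varrho_n\to0$.
\end{proof}

\section{Interface Problems}\label{S:interface}

From now on $f\lesssim g$ means $f\leq Cg$ with $C$ depending only on $\lambda$. We
write $f\asymp g$ if both are positive and $f\lesssim g\lesssim f$.

\subsection{The Matching Condition on All Levels}\label{S:match}

Each block of level $n+1$ is glued from two blocks of level $n$. Exactly one of these
four junctions has the type $\pl|\pl$, namely $X_n|B_n$. We call the other three
{\em regular}. The two mismatches that matter are
\[
M_n=J(Y_n,A_n),\qquad K_n=J(X_n,B_n).
\]
The first belongs to the interface of $\omega^*$, and we want it to tend to zero. The
second belongs to a copy of the interface. Indeed
\[
Y_{n+1}|A_{n+1}=X_nY_n|A_nB_n,\qquad X_{n+1}|B_{n+1}=\bar X_nY_n|A_n\bar B_n .
\]
On both sides the copy continues with $\mi$ where the interface continues with $\pl$.
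By Lemma \ref{L:order} the two resulting detunings have the same sign, so they cannot
cancel.

We say that level $n$ is {\em $\delta$-ordered} at $E$ if $E$ is not an eigenvalue of
any of its blocks and the inequalities \eqref{E:order} hold at $E$ up to an error
$\delta$. Let $\delta_0=\min\{\beta/2,1/100\}$. On a $\delta_0$-ordered level all
values of $\ell$ and $r$, the differences $\ell(B_n)-\ell(\bar B_n)$ and
$r(X_n)-r(\bar X_n)$, and the values of $J$ at regular junctions are $\asymp1$.
Moreover $|K_n|\lesssim1$. If $K_n\neq0$, we put
\[
S_n=\max\Big\{T_n,\frac{|\tau(X_n)|}{\sqrt{|K_n|}},\frac{|\tau(B_n)|}{\sqrt{|K_n|}}\Big\},\qquad
p_n=\frac{\tau(A_n)^2}{J(A_n,B_n)},\qquad q_n=\frac{\tau(Y_n)^2}{J(X_n,Y_n)} .
\]
For even $n$ the denominator of $q_n$ is $K_n$ and that of $p_n$ is regular. For odd
$n$ it is the other way round. In both cases $|p_n|+|q_n|\lesssim S_n^2$.

\begin{lemma}[One level]\label{L:one}
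Let level $n$ be $\delta$-ordered at $E$ with $\delta\leq\delta_0$, and let $K_n\neq0$.
\begin{itemize}
\item[(a)] $T_{n+1}\lesssim S_n^2$, and level $n+1$ is $(\delta+CS_n^2)$-ordered with $C=C(\lambda)$.
\end{itemize}
Suppose in addition that level $n+1$ is $\delta_0$-ordered.
\begin{itemize}
\item[(b)] With suitable $\gamma_1,\dots,\gamma_4\asymp1$,
\begin{gather}
K_{n+1}-M_{n+1}=\gamma_1p_n+\gamma_2q_n,\qquad M_n-M_{n+1}=\gamma_3p_n+\gamma_4q_n,\label{E:detune}\\
M_n-K_{n+1}\asymp\tau(A_n)^2+\tau(Y_n)^2 .\label{E:MK}
\end{gather}
\item[(c)] If $K_{n+1}\gtrsim\tau(A_n)^2+\tau(Y_n)^2$, then $S_{n+1}\lesssim T_n+T_{n+1}$.
The hypothesis holds whenever $K_n>0$ and $M_{n+1}\geq0$.
\item[(d)] $\varrho_{n+2}\lesssim\varrho_n^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is immediate from Lemma \ref{L:glue}. For (b), equations \eqref{E:AB},
\eqref{E:XY} and \eqref{E:glue} give
\begin{align*}
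\ell(A_{n+1})&=\ell(A_n)+\ell(B_n)p_n,&
\ell(A_{n+1})-\ell(B_{n+1})&=\frac{\ell(B_n)-\ell(\bar B_n)}{J(A_n,\bar B_n)}\,p_n,\\
r(Y_{n+1})&=r(Y_n)+r(X_n)q_n,&
r(Y_{n+1})-r(X_{n+1})&=\frac{r(X_n)-r(\bar X_n)}{J(\bar X_n,Y_n)}\,q_n .
\end{align*}
The junctions $A_n|\bar B_n$ and $\bar X_n|Y_n$ are regular, so \eqref{E:detune}
follows. For the same reason $\ell(B_{n+1})-\ell(A_n)\asymp\tau(A_n)^2$ and
$r(X_{n+1})-r(Y_n)\asymp\tau(Y_n)^2$, which gives \eqref{E:MK}. Also
\begin{equation}\label{E:tauXB}
|\tau(X_{n+1})|\asymp|\tau(\bar X_n)\tau(Y_n)|,\qquad
|\tau(B_{n+1})|\asymp|\tau(A_n)\tau(\bar B_n)| .
\end{equation}
Division by $\sqrt{K_{n+1}}$ proves the first statement in (c). The second follows
from \eqref{E:detune}. For (d) we use \eqref{E:O}: the three junctions in
$\bar O_{n+2}$ are regular, and those in $O_{n+2}$ have $0<|J|\lesssim1$.
\end{proof}

\begin{lemma}[All levels]\label{L:all}
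There are $C_0,\varepsilon_0>0$, depending only on $\lambda$ and with
$C_0\varepsilon_0\leq\frac12$, such that the following holds. Suppose that at $E$
\begin{equation}\label{E:start}
\text{level $m$ is $\delta$-ordered with }\delta\leq\delta_0/2,\qquad K_m>0,\qquad S_m\leq\varepsilon_0 .
\end{equation}
Let $n\geq m$ and suppose $M_k\geq0$ for $m<k\leq n$. Then the levels $m,\dots,n+1$ are
$(\delta+\delta_0/8)$-ordered, and for $m\leq k\leq n$
\begin{equation}\label{E:all}
K_k>0,\qquad S_k\leq\mu_k:=(C_0S_m)^{2^{\lfloor(k-m)/2\rfloor}},\qquad 0<M_k-M_{n+1}\lesssim\mu_k^2 .
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $n$, which also shows that each $M_k$ is defined when it is needed.
As long as the levels are $\delta_0$-ordered, Lemma \ref{L:one}(a),(c) gives
$K_{k+1}>0$, $T_{k+1}\leq C_1S_k^2$ and $S_{k+1}\leq C_1\max\{T_k,S_k^2\}$, with some
$C_1=C_1(\lambda)\geq1$. Hence $S_{m+1}\leq C_1S_m$ and
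\[
C_1^2S_{k+2}\leq\max\{C_1^2S_k,C_1^2S_{k+1}\}^2 .
\]
This gives $S_k\leq\mu_k$ with $C_0=C_1^3$. Since $\mu_k\leq\frac12$, we have
$\sum_{j\geq k}\mu_j^2\leq4\mu_k^2$. By Lemma \ref{L:one}(a) the errors in
\eqref{E:order} therefore grow in total by at most $\delta_0/8$ if $\varepsilon_0$ is
small, and the induction continues. The last estimate in \eqref{E:all} follows by
summing \eqref{E:detune}, in which $p_k,q_k>0$.
\end{proof}

We take $\varepsilon_0\leq1$ so small that, in Lemma \ref{L:one}(d),
$\varrho_n\leq\varepsilon_0$ implies $\varrho_{n+2}\leq\varrho_n/2$. The next lemma
turns the matching of the blocks into an eigenfunction.

\begin{lemma}[Gluing]\label{L:eigen}
Suppose that at $E$ condition \eqref{E:start} holds, $M_k\geq0$ for all $k>m$,
$M_k\to0$, and $\varrho_k\leq1$ for all large $k$. Then $E$ is an eigenvalue of
$H_{\omega^*}$, and the eigenfunction satisfies \eqref{E:decay}.
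\end{lemma}

\begin{proof}
Call a sequence {\em rapidly decreasing} if it is $O(e^{-c2^{k/2}})$ for some $c>0$.
By \eqref{E:all} this holds for $S_k$ and $M_k$. It also holds for $K_k$, since
$0<K_k\leq M_{k-1}$ by \eqref{E:MK}.

Let $\nu_k$ be the maximum of $|\tau(v)/J(v,w)|$ and $|\tau(w)/J(v,w)|$ over the four
junctions $v|w$ that form the blocks of level $k+1$. We claim that $\nu_k$ is rapidly
decreasing. For regular junctions this is clear. For the remaining one,
\eqref{E:detune} gives
\[
K_{k+1}\gtrsim\sqrt{p_kq_k}\asymp|\tau(A_k)\tau(Y_k)|/\sqrt{K_k}.
\]
With \eqref{E:tauXB} we obtain
\[
\frac{|\tau(X_{k+1})|+|\tau(B_{k+1})|}{K_{k+1}}\lesssim
\sqrt{K_k}\,\Big(\Big|\frac{\tau(\bar X_k)}{\tau(A_k)}\Big|+\Big|\frac{\tau(\bar B_k)}{\tau(Y_k)}\Big|\Big)
=\sqrt{K_k}\,(1+\varrho_k),
\]
which proves the claim.

Let $h_k$ be the largest absolute value of an entry in the first or last column of
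$G_w$, over the blocks $w$ of level $k$. By \eqref{E:column},
$h_{k+1}\leq(1+C\nu_k)h_k$, so $h_k$ is bounded. Let $\psi_k^+$ be the first column of
$G_{A_k}$, placed on the sites $0,\dots,2^k-1$ and extended by zero to the right. Again
by \eqref{E:column}, $\|\psi^+_{k+1}-\psi^+_k\|_\infty\lesssim\nu_kh_k$. Thus
$\psi_k^+$ converges uniformly to some $\psi^+$, and $\sup_{j\geq2^k}|\psi^+(j)|$ is
rapidly decreasing. If we set $\psi^+(-1)=1$, then $\psi^+$ solves \eqref{E:H} with
$\omega=\omega^*$ at all sites $j\geq0$. In the same way the last columns of $G_{Y_k}$
give a decaying solution $\psi^-$ at all sites $j\leq-1$, with $\psi^-(0)=1$. The ratio
functions of these two solutions are
\[
R_+=\frac{\psi^+(0)}{\psi^+(-1)}=\lim_{k\to\infty}\ell(A_k),\qquad
R_-=\frac{\psi^-(0)}{\psi^-(-1)}=\lim_{k\to\infty}\frac1{r(Y_k)} .
\]
Since $M_k\to0$, we have $R_+=R_-$. So $\psi^+$ and $R_+\psi^-$ agree at the sites $-1$
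and $0$, and together they form an eigenfunction satisfying \eqref{E:decay}.
\end{proof}

\subsection{Point Spectrum at the Spectral Edge}\label{S:edge}

\begin{theorem}\label{T:edge}
Let $\lambda\geq1$. Then $E_*=\max\Sigma$ is an eigenvalue of $H_{\omega^*}$, and the
eigenfunction satisfies \eqref{E:decay}.
\end{theorem}

\begin{proof}
At $E_*$ all levels $n\geq3$ are $0$-ordered, and $K_n,M_n>0$ by Lemma \ref{L:pos}.
Lemmas \ref{L:order} and \ref{L:one}(c) give $S_n\to0$ and $\varrho_n\to0$. By
continuity there are $m$ and $E_-<E_*$ such that
\begin{equation}\label{E:window}
\text{on }[E_-,E_*]:\quad\eqref{E:start}\text{ holds with }\delta=\delta_0/8,
\quad\text{and}\quad\varrho_m,\varrho_{m+1}\leq\varepsilon_0 .
\end{equation}
Let $n>m$ be so large that $E_n\geq E_-$. By Lemma \ref{L:pos}(b), the blocks $Y_k$ and
$A_k$ with $k\leq n$ are subcritical for $E\geq E_n$. By Lemmas \ref{L:glue} and
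\ref{L:pos}(c) we have $M_n(E_n)=0$ and $M_k\geq0$ on $[E_n,E_*]$ for $k\leq n$. So
Lemma \ref{L:all} applies on this interval. For $m\leq k<n$ it gives
\[
M_k(E_n)=M_k(E_n)-M_n(E_n)\lesssim2^{-2^{\lfloor(k-m)/2\rfloor}} .
\]
Letting $n\to\infty$ we get the same bound for $M_k(E_*)$. Thus $M_k(E_*)\to0$, and
Lemma \ref{L:eigen} applies.
\end{proof}

Let $N(E)$ be the integrated density of states, that is, the limit of $2^{-j}$ times
the number of eigenvalues of $H_{A_j}$ in $(-\infty,E]$.

\begin{corollary}\label{C:ids}
Let $\lambda\geq1$. There is $c>0$ such that
$N(E_*)-N(E_*-\epsilon)\geq c/(\log\epsilon)^2$ for all small $\epsilon>0$. In
particular, $N$ is not H\"older continuous.
\end{corollary}

\begin{proof}
The restriction of the eigenfunction to $[-2^n,2^n-1]$ is a trial function for
$H_{Y_nA_n}$, and it gives $E_*-E_n\leq Ce^{-c2^{n/2}}$. By \eqref{E:AB} and
\eqref{E:A3}, every block of level $n+6$ contains $A_{n+3}$, and hence contains
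$Y_nA_n$ in its interior. So $A_j$ contains $2^{j-n-6}$ disjoint, non-adjacent copies
of $Y_nA_n$. The min-max principle gives $1-N(E)\geq2^{-n-6}$ for $E<E_n$. Now take the
smallest $n$ with $Ce^{-c2^{n/2}}<\epsilon$.
\end{proof}

\paragraph{Numerical illustration}
For $\lambda=1$, solving $M_n=0$ with the continued fractions \eqref{E:cf} gives
$E_2\approx2.714$, $E_3\approx2.738$ and $E_4\approx2.742$. These values are not used
in the proofs.

\subsection{Point Spectrum below the Spectral Edge}\label{S:inside}

Slightly below $E_*$ the copy $X_{n+1}|B_{n+1}$ of the interface becomes resonant. There
the ratio function of the right half-line has a pole, and this produces a second
matching. For one level the two detunings in \eqref{E:detune} then have opposite
signs, and we must check that one of them dominates.

\begin{theorem}\label{T:many}
Let $\lambda\geq1$. For every sufficiently large even $n$ the operator $H_{\omega^*}$
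has an eigenvalue in $(E_n,E_*)$ whose eigenfunction satisfies \eqref{E:decay}. In
particular, $H_{\omega^*}$ has infinitely many eigenvalues.
\end{theorem}

\begin{proof}
Take $m$ as in \eqref{E:window} and let $n$ be even and large. All terms $o(1)$ refer
to $n\to\infty$ and are uniform in $E$. As in the previous proof, Lemma \ref{L:all}
applies on $[E_n,E_*]$. On this interval the levels $m,\dots,n+1$ are
$\delta_0/4$-ordered, and $S_{n-4},\dots,S_n$, $T_{n+1}$ and $\varrho_n$ are $o(1)$. By
\eqref{E:MK} and the monotonicity in Lemma \ref{L:glue},
\[
0<K_n\leq M_{n-1}\leq M_{n-1}(E_*)=o(1).
\]
Write $a_k,b_k,c_k,d_k$ for the absolute values of
$\tau(A_k),\tau(B_k),\tau(\bar B_k),\tau(\bar A_k)$. For $m\leq k\leq n+1$, equation
\eqref{E:glue} gives
\begin{equation}\label{E:abcd}
\begin{array}{ll}
b_{k+1}\asymp a_kc_k,\quad d_{k+1}\asymp c_kd_k&\text{ for all }k,\\
a_{k+1}\asymp a_kb_k,\quad c_{k+1}=b_kd_k/K_k&\text{ for even }k,\\
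c_{k+1}\asymp b_kd_k&\text{ for odd }k .
\end{array}
\end{equation}

\step{Step 1: $b_nd_n/c_n=o(1)$.}
By Lemma \ref{L:one}(c), $K_{n-2}\gtrsim\tau(Y_{n-3})^2=c_{n-3}^2$. Thus
\eqref{E:abcd} gives $c_{n-1}\lesssim a_{n-3}d_{n-3}$, and then
\[
\frac{b_nd_n}{c_n}\asymp\frac{a_{n-1}c_{n-1}^2}{b_{n-1}}\asymp\frac{b_{n-2}c_{n-1}^2}{c_{n-2}}
\lesssim\frac{a_{n-3}^3c_{n-3}d_{n-3}}{b_{n-3}}\asymp a_{n-3}^2c_{n-3}b_{n-4}d_{n-4}=o(1).
\]

\step{Step 2: the second matching.}
Put $\kappa=a_n^2+b_n^2/K_n\asymp p_n+q_n$. The function $K_{n+1}$ is continuous and
increasing on $[E_n,E_*]$, and it is positive at $E_*$. Since $M_n(E_n)=0$, equation
\eqref{E:MK} gives $-K_{n+1}(E_n)\gtrsim a_n^2$. Let $F\in(E_n,E_*)$ be the zero of
$K_{n+1}$. On $[E_n,F)$ we have $K_{n+1}<0\leq M_n$, and so \eqref{E:detune} gives
\begin{equation}\label{E:Mneg}
-M_{n+1}\asymp\kappa=o(1).
\end{equation}
The only block of level $n+2$ formed at a non-regular junction is
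$A_{n+2}=A_{n+1}B_{n+1}$. With $\theta=a_{n+1}^2/|K_{n+1}|$ we have
\begin{equation}\label{E:theta}
\ell(A_{n+2})=\ell(A_{n+1})-\theta\,\ell(B_{n+1}),\qquad M_{n+2}=\gamma\theta-\kappa',
\end{equation}
where $\gamma=r(Y_{n+2})\ell(B_{n+1})\asymp1$ and $\kappa'=r(Y_{n+2})\ell(A_{n+1})-1$.
Because $0<r(Y_{n+2})-r(Y_{n+1})=o(1)$, equation \eqref{E:Mneg} shows that
$\kappa\lesssim\kappa'=o(1)$.

At $E_n$ we have $\theta\lesssim b_n^2\leq K_n\kappa$, and hence $M_{n+2}(E_n)<0$ for
large $n$. As $E\uparrow F$ we have $\theta\to\infty$ and $M_{n+2}\to+\infty$. Fix a
small $\eta>0$ depending only on $\lambda$. By the intermediate value theorem there is
an interval $I=[E',E'']\subset(E_n,F)$ with
\[
M_{n+2}(E')=0,\qquad M_{n+2}(E'')=\eta,\qquad0\leq M_{n+2}\leq\eta\ \text{ on }I .
\]
By \eqref{E:theta}, $\kappa\lesssim\theta\lesssim\eta$ on $I$ for large $n$. From now on
$E\in I$.

\step{Step 3: level $n+2$.}
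Since $b_{n+1}/a_{n+1}\asymp c_n/b_n=\varrho_n$, equation \eqref{E:glue} gives
\begin{equation}\label{E:anew}
a_{n+2}\asymp\theta\varrho_n=o(1),\qquad|r(A_{n+2})-r(B_{n+1})|\asymp\theta\varrho_n^2=o(1).
\end{equation}
By \eqref{E:theta} and \eqref{E:anew}, level $n+2$ is $3\delta_0/8$-ordered if $\eta$
is small and $n$ is large, and $T_{n+2}=o(1)$. From \eqref{E:MK} and \eqref{E:Mneg} we
get $-K_{n+2}\geq-M_{n+1}\gtrsim\kappa$. Using $\kappa\geq a_n^2$ in the first of the
following estimates and $\kappa\geq b_n^2/K_n$ in the second, we find
\[
\frac{b_{n+2}^2}{|K_{n+2}|}\lesssim b_n^2c_{n+1}^2=o(1),\qquad
\frac{d_{n+2}^2}{|K_{n+2}|}\lesssim c_n^2d_n^2\,\frac{d_n^2}{K_n}=o(1).
\]
Hence $S_{n+2}=o(1)$. By Lemma \ref{L:one}(a), level $n+3$ is $\delta_0/2$-ordered and
$T_{n+3}=o(1)$.

\step{Step 4: one detuning dominates.}
Now $p_{n+2}>0>q_{n+2}$. By \eqref{E:anew} and \eqref{E:abcd},
\[
p_{n+2}\asymp a_{n+2}^2\gtrsim\frac{\kappa^2c_n^2}{b_n^2},\qquad
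|q_{n+2}|=\frac{b_{n+2}^2}{|K_{n+2}|}\lesssim\frac{a_n^2b_n^4d_n^2}{K_n^2\,\kappa}.
\]
Since $\kappa^3\geq a_n^2b_n^4/K_n^2$, Step 1 gives
$|q_{n+2}|/p_{n+2}\lesssim(b_nd_n/c_n)^2=o(1)$. Therefore \eqref{E:detune} yields
\[
K_{n+3}-M_{n+3}\asymp p_{n+2}\gtrsim a_{n+2}^2+b_{n+2}^2,\qquad0<M_{n+2}-M_{n+3}=o(1).
\]
In particular $M_{n+3}(E')<0$ and $M_{n+3}(E'')\geq\eta/2$. Let $F_{n+3}$ be the
largest zero of $M_{n+3}$ in $I$. On $[F_{n+3},E'']$ we have $M_{n+3}\geq0$. So
$K_{n+3}>0$ there, and $S_{n+3}=o(1)$ by Lemma \ref{L:one}(c). Thus \eqref{E:start}
holds on this interval with $n+3$ in place of $m$.

\step{Step 5: passage to the limit.}
We apply Lemma \ref{L:all} from level $n+3$ on. At $E''$ the total decrease of the
$M_k$ is $\lesssim S_{n+3}^2=o(1)$, so by induction $M_k(E'')>0$ for all $k\geq n+3$.
Suppose that $F_k$ has been found with $M_k(F_k)=0$ and $M_{n+3},\dots,M_k\geq0$ on
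$[F_k,E'']$. Then $M_{k+1}$ is continuous on this interval and negative at $F_k$. Let
$F_{k+1}$ be its largest zero there. The points $F_k$ increase to some $E\in I$, and
$M_k(E)\geq0$ for all $k\geq n+3$. For $j>k$, estimate \eqref{E:all} gives
\[
M_k(F_j)=M_k(F_j)-M_j(F_j)\lesssim2^{-2^{\lfloor(k-n-3)/2\rfloor}} .
\]
Letting $j\to\infty$ we conclude that $M_k(E)\to0$. At $E$ all levels $k\geq m$ are
$\delta_0$-ordered and have $K_k\neq0$. Hence $\varrho_k\leq1$ for $k\geq m$, by
\eqref{E:window} and Lemma \ref{L:one}(d). Lemma \ref{L:eigen} now shows that $E$ is an
eigenvalue.

The eigenvalues found in this way are smaller than $E_*$ and tend to $E_*$ as
$n\to\infty$. So infinitely many of them are distinct.
\end{proof}

\begin{corollary}\label{C:all}
Let $|\lambda|\geq1$. For every shift $\omega$ of $\omega^*$ or of $-\omega^*$, and
hence for a dense set of $\omega\in\Omega$, the operator $H_\omega$ has infinitely many
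eigenvalues with eigenfunctions satisfying \eqref{E:decay}. Each of the two end points
of $\Sigma$ is an eigenvalue of $H_{\omega^*}$ or of $H_{-\omega^*}$.
\end{corollary}

\begin{proof}
By \eqref{E:A3} the negative of a legal word is legal, so $-\omega^*\in\Omega$.
Conjugation with $(-1)^k$ turns the operator with potential $V$ into the negative of
the operator with potential $-V$. The claims follow from Theorems \ref{T:edge} and
\ref{T:many} and the minimality of $\Omega$.
\end{proof}

\noindent
{\em Remark.} The condition $\lambda\geq1$ enters only through Lemma \ref{L:order}. For
small $\lambda$ the ratio functions at the ends $\pl$ and $\mi$ are close to each
other, and the estimates on levels $2$ and $3$ no longer start the induction. We have
no proof of the ordering in that range. Our results also leave open whether
$H_{\omega^*}$ has a singular continuous part, and whether $H_\omega$ has eigenvalues
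for almost every $\omega$.

\end{document}
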